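\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\bdy}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\pos}{\operatorname{pos}}

\title{Dehn filling and the components of deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper enumerates the connected components of the deformation space $AH(M)$ for every compact, orientable, hyperbolizable $3$--manifold $M$. Anderson, Canary, and McCullough did this when $\bdy M$ is incompressible, and Canary posed the compressible case as a problem. We show that a component is determined by its restrictions to the one-ended free factors of $\pi_1(M)$, together with the positions of the $1$--handles up to an explicit equivalence relation. The relation arises because a sequence of long Dehn fillings can carry the foot of a handle from one boundary component to another.

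We give two applications. If $\pi_1(M)$ is a free product of orientable surface groups and cyclic groups, then $AH(M)$ is connected, although its interior may have infinitely many components. If $M$ is built from acylindrical pieces and $1$--handles, then no two components of the interior bump, but infinitely many of them accumulate on each one.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, orientable, hyperbolizable $3$--manifold with non-abelian fundamental group $G$. The deformation space $AH(M) = AH(G)$ consists of the conjugacy classes of discrete, faithful representations $\rho \colon G \to \mathrm{PSL}(2,\mathbb{C})$, with the topology of algebraic convergence. Every such $\rho$ has a \emph{type}: the marked, oriented homeomorphism type of a compact core of $N_\rho = \HH^3/\rho(G)$. The interior of $AH(M)$ has one component for each type. However, the type can jump in a limit, which makes the components of $AH(M)$ itself much harder to list.

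Dehn filling is the main source of such jumps. Futer, Purcell, and Schleimer \cite{FPS1, FPS2} showed that the thick part of a cusped manifold embeds in any long filling, with a bilipschitz constant that tends to $1$ at an explicit rate. Thus a single cusped manifold produces convergent sequences of representations, whose types can be read off from the topology. We use this idea, in its qualitative form, to list the components of $AH(M)$ for every $M$.

\subsection{Prior work on bumping}

Two components of the interior of $AH(M)$ \emph{bump} if their closures meet. Anderson and Canary \cite{AC} found the first examples, by wrapping a compact core around a rank two cusp and then filling the cusp. Anderson, Canary, and McCullough \cite{ACM} proved that when $\bdy M$ is incompressible, every jump in type is a \emph{shuffle}, which reorders the pieces attached to some solid tori. In that case the components of $AH(M)$ are open, and correspond to types up to shuffling. See Theorem~\ref{Thm:ACM}.

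Less is known when $\bdy M$ is compressible. Canary and McCullough \cite{CM} determined when there are infinitely many types. Anderson and Canary \cite{ACcores} studied limits without new parabolics. Brock, Bromberg, Canary, and Minsky \cite{BBCM} ruled out bumping at quasiconformally rigid points. In his list of open problems, Canary asks for a complete enumeration of the components of $AH(M)$ when $\bdy M$ is compressible \cite[Section 10]{Canary:Bump}. That is the problem we solve.

Drilling and filling theorems were previously used by Bromberg \cite{Bromberg} and Magid \cite{Magid} to study a different aspect of $AH(M)$, namely local connectivity.

\subsection{The enumeration}

Write $G = A_1 * \cdots * A_r * F$, where $F$ is free and each $A_i$ is one-ended. A \emph{factor} is a conjugate of some $A_i$. A compact core of $N_\rho$ is assembled from balls, $1$--handles, and pieces with incompressible boundary. In the universal cover, each factor $A$ stabilizes a single lift $\wt M_A$ of such a piece. The boundary planes of $\wt M_A$ that do not face rank two cusps are its \emph{sides}. Every other factor $B$ lies \emph{behind} one side of $A$, namely the side separating $\wt M_A$ from $\wt M_B$.

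An element $c \in A$ is \emph{pinchable} at a side $D$ if it preserves $D$, represents a simple closed curve on the corresponding boundary surface, and generates its own centralizer. We use the smallest $A$--invariant equivalence relation on sides that obeys the following rule:
\begin{quote}
If $c$ is pinchable at $D$, and $D'$ is equivalent to $c^k D'$ for some $k \geq 1$, then $D'$ is equivalent to $D$.
\end{quote}
If the piece can be shuffled, the rule is applied to all of its shuffles at once. See Definition~\ref{Def:Classes}. The equivalence classes can be found by cutting along finitely many annuli and disks; see Lemma~\ref{Lem:FG}.

\begin{theorem}\label{Thm:Main}
Two representations $\rho, \rho' \in AH(M)$ lie in the same connected component if and only if both of the following hold.
\begin{enumerate}
\item For every factor $A$, the restrictions $\rho|_A$ and $\rho'|_A$ lie in the same component of $AH(A)$.
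\item For every pair of distinct factors $A, B$, the factor $B$ lies behind equivalent sides of $A$ in $N_\rho$ and in $N_{\rho'}$.
\end{enumerate}
\end{theorem}

Condition (1) is decided by \cite{ACM}. The invariants that occur are exactly those read off from the labeled trees of Definition~\ref{Def:Diagram}. The theorem allows $M$ to have torus boundary components. It concerns connected components, and makes no claim about path components.

\subsection{How to prove the enumeration}

The rule above comes from Dehn filling. Drill out a curve $c$ that is pinchable at $D$, and let $t$ be the meridian of the new cusp. In the filling along $t c^{-n}$, we have $c^n = t$. A handle attached at $c^n D'$ therefore converges, as $n \to \infty$, to a handle that first travels around the cusp. In the algebraic limit, this handle is attached at $D$. See Proposition~\ref{Prop:Foot}. The convergence of $c^n$ to $t$ is the phenomenon used by Kerckhoff and Thurston \cite{KT}, and the construction is modeled on the wrapping of \cite{AC}. Together with moves on trees, it proves that (1) and (2) are sufficient.

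For necessity, we must control all limits. The same construction shows that the class of the side in front of $B$ is \emph{not} a locally constant function of $\rho$. Instead, we prove that it is continuous for a certain metric on the set of classes. Since there are only countably many classes, it is constant on connected sets.

\subsection{Application to counting components}

Theorem~\ref{Thm:Main} gives a dichotomy that has no analogue for incompressible boundary.

\begin{corollary}\label{Cor:Dichotomy}
Suppose that $G$ is freely decomposable. Choose a component $\calC_i$ of each $AH(A_i)$, and let $X$ be the set of all $\rho \in AH(M)$ with $\rho|_{A_i} \in \calC_i$ for every $i$. If each $\calC_i$ has only one class of sides, then $X$ is connected. Otherwise, $X$ has infinitely many components, and none of them is open.
\end{corollary}

Both alternatives occur.

\begin{corollary}\label{Cor:Surface}
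If $G$ is a free product of infinite cyclic groups and fundamental groups of closed, orientable hyperbolic surfaces, then $AH(M)$ is connected. For $G = \pi_1(S) * \ZZ * \ZZ$, the interior of $AH(M)$ nevertheless has infinitely many components.
\end{corollary}

\begin{corollary}\label{Cor:Acyl}
Suppose that $G$ is freely decomposable and not free, and that every factor is the fundamental group of an acylindrical manifold. Then each component of $AH(M)$ consists of the representations of a single type. Thus no two components of the interior bump. However, infinitely many of them accumulate on each one.
\end{corollary}

For example, take an acylindrical manifold with two boundary components, and attach a $1$--handle with both feet on one of them. Hyperbolic structures on this manifold can converge to a structure on the manifold in which the handle joins the two components.

\subsection{Organization}

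Section~\ref{Sec:Basics} reviews background and defines the invariants. Section~\ref{Sec:Filling} builds limits by Dehn filling, and Section~\ref{Sec:Trees} uses them to prove sufficiency. Section~\ref{Sec:Stable} studies the stabilizers of classes. Section~\ref{Sec:Metric} constructs the metric on classes. Finally, Section~\ref{Sec:Continuity} proves necessity and derives the corollaries.

\section{Deformation space basics}\label{Sec:Basics}

This section collects the results that we quote about types, and sets up a combinatorial description of them.

\subsection{Types, shuffles, and fillings}

Two oriented manifolds marked by $G$ have the same \emph{type} if they are related by an orientation-preserving homeomorphism that respects the markings up to homotopy. All compact cores of $N_\rho$ have the same type \cite{MMS}. For a factor $A \cong \ZZ^2$, the core is $T^2 \times I$, and the type also records which torus faces the cusp. The two resulting types correspond to the two components of $AH(A)$.

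\begin{theorem}\label{Thm:Density}
The representations of any given hyperbolizable type form a non-empty connected subset of $AH(M)$.
\end{theorem}

\begin{proof}
The geometrically finite representations of that type without rank one cusps form a non-empty connected set, by the theorems of Thurston and Ahlfors--Bers; see \cite[Chapter 7]{CM}. Every $\rho \in AH(M)$ is a strong limit of geometrically finite representations without rank one cusps. This is the density theorem \cite{NS, Ohshika11}, combined with \cite{Ohshika98} to open the cusps. Under strong convergence, a compact core of the limit embeds in the approximates, which therefore have the type of $\rho$.
\end{proof}

\begin{definition}\label{Def:Shuffle}
A solid torus $U$ in a compact $3$--manifold $W$ is \emph{primitive} if $U \cap \bdy W$ is a non-empty union of annuli, each carrying $\pi_1(U)$. Given disjoint primitive solid tori, the closures of the components of their complement are called \emph{pages}. A \emph{shuffle} of $W$ is obtained by reattaching the frontier annuli of the pages to each solid torus in a new cyclic order, respecting orientations. It is marked by a homotopy equivalence that is the identity on the pages.
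\end{definition}

Any two such homotopy equivalences differ by Dehn twists along the frontier annuli. Thus the type of a shuffle depends only on the cyclic orders.

\begin{theorem}[Anderson--Canary--McCullough \cite{ACM}, with the density theorem]\label{Thm:ACM}
Let $M_0$ be compact, oriented, and hyperbolizable, with non-empty incompressible boundary and non-abelian fundamental group $A$. Let $V$ be the union of the primitive solid torus components of its characteristic submanifold. Then the representations whose type is a shuffle of $M_0$ along $V$ form a component of $AH(A)$, and this component is open.
\end{theorem}

By the enclosing property of the characteristic submanifold \cite{JS, Johannson}, the core of each component of $V$ generates its own centralizer. Distinct components carry non-conjugate subgroups.

\begin{theorem}[Filling theorem]\label{Thm:Filling}
Let $\wh W$ be a compact $3$--manifold whose interior has a hyperbolic structure with holonomy $\chi$. Let $W_n$ be Dehn fillings of a fixed set of rank two cusps, along slopes whose normalized lengths tend to infinity. Let $q_n \colon \wh W \to W_n$ be the inclusions. Then, for large $n$, the interior of $W_n$ has a hyperbolic structure with holonomy $\chi_n$, and $\chi_n \circ (q_n)_* \to \chi$.
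\end{theorem}

\begin{proof}
Fix $\epsilon > 0$ and $J > 1$. By \cite[Theorem 1.3]{FPS2}, which extends \cite[Corollary 9.34]{FPS1} to infinite volume, every sufficiently long filling is hyperbolic and receives a $J$--bilipschitz inclusion of the $\epsilon$--thick part of $\wh W$. Choose $\epsilon$ so that this thick part contains a compact core, and let $J \to 1$.
\end{proof}

\subsection{Handle diagrams}

Recall that distinct factors intersect trivially, and that each factor is its own normalizer.

\begin{definition}\label{Def:Diagram}
A \emph{Grushko tree} is a minimal $G$--tree with trivial edge stabilizers, whose non-trivial vertex stabilizers are the factors. We write $v_A$ for the vertex fixed by $A$. A \emph{diagram} consists of the following $G$--equivariant data:
\begin{itemize}
\item a Grushko tree $T$,
\item a type $\tau_A$ for each factor $A$,
\item for each half-edge at $v_A$, a side of $\tau_A$, called its \emph{label}.
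\end{itemize}
\end{definition}

A diagram determines a type for $G$. Take a copy of the universal cover of $\tau_A$ for each $v_A$, and a ball for each remaining vertex. For each edge, attach an oriented $1$--handle with its feet on the sides given by the labels. Do this equivariantly, and take the quotient by $G$. The result is irreducible and atoroidal, hence hyperbolizable. Conversely, cutting a compact core along a maximal system of essential disks shows that every type comes from a diagram.

\subsection{Regions and classes}\label{Sec:Regions}

Fix a non-abelian factor $A$ and a component $\calC$ of $AH(A)$. Choose $M_0$ and $V$ representing $\calC$, as in Theorem~\ref{Thm:ACM}. Every type $\tau$ occurring in $\calC$ is represented by a shuffle $M_\tau$ of $M_0$, with solid tori $V_\tau$.

A \emph{region} of $\tau$ is a component of the preimage of $\bdy M_\tau \cup V_\tau$ in the universal cover. Let $K_0 \subset M_0$ be the complement of an open regular neighborhood of $\bdy M_0 \cup V$, and let $\wt K_0$ be its preimage in $\wt M_0$. Since $K_0$ lies in the pages, it embeds in every $M_\tau$. The shuffle identifies the regions of all the types $\tau$ with one another, and with the components of the complement of $\wt K_0$. A \emph{cusp region} is one that covers a boundary torus. The other regions are \emph{ordinary}, and every side lies in one of them.

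\begin{definition}\label{Def:Classes}
An element $c \in A$ is \emph{pinchable} at an ordinary region $S$ if it is pinchable at a side $D \subset S$ of some type $\tau$ in $\calC$. Let $\sim$ be the smallest $A$--invariant equivalence relation on ordinary regions with the following property:
\begin{equation}\label{Eqn:P}
\text{if $c$ is pinchable at $S$ and $c^k S' \sim S'$ for some $k \geq 1$, then $S' \sim S$.}
\end{equation}
The equivalence classes are called \emph{classes}. The class of a side is the class of its region. The stabilizer of a class $E$ is denoted $H_E$.
\end{definition}

A factor isomorphic to $\ZZ^2$ has one side, and we regard it as having one class.

\begin{lemma}\label{Lem:Pinchable}
For a non-abelian factor, every side $D$ has a pinchable element $c$. If $E$ is a class not containing $D$, then the classes $c^n E$ are pairwise distinct.
\end{lemma}

\begin{proof}
Suppose that a simple closed curve $c$ on $D$ commutes with some $z \notin \langle c \rangle$. Then $c$ preserves the distinct sides $D$ and $zD$, so it bounds an essential singular annulus. Thus $c$ is homotopic, within the boundary, into the characteristic submanifold. Unless $M_\tau$ is an $I$--bundle, we may choose a simple curve for which this fails. If $M_\tau$ is an $I$--bundle, lift a two-sided non-separating curve from the base. The second claim is \eqref{Eqn:P}.
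\end{proof}

\begin{definition}\label{Def:Position}
Choose a diagram for $\rho$, and let $A \neq B$ be factors. The \emph{position} $\pos_\rho(A,B)$ is the class of the label on the first half-edge of the path from $v_A$ to $v_B$.
\end{definition}

Theorem~\ref{Thm:Continuity} will show that the position does not depend on the choices. Condition (2) of Theorem~\ref{Thm:Main} says that $\pos_\rho = \pos_{\rho'}$.

\section{Moving handles by Dehn filling}\label{Sec:Filling}

The goal of this section is Corollary~\ref{Cor:Relabel}, which says that a label can be changed within its class without leaving a component of $AH(M)$. We obtain it from two limits, both built in the following way.

Let $W$ be the manifold of a diagram. Let $U_1, \ldots, U_p$ be disjoint primitive solid tori in $W$. Assume that each core $c_j$ generates its own centralizer, and that the subgroups $\langle c_j \rangle$ are pairwise non-conjugate. Drill out the cores to obtain $\wh W$. Then $U_j$ becomes $\wh U_j \cong T^2 \times I$, with fundamental group generated by $c_j$ and the meridian $t_j$.

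The manifold $\wh W$ is irreducible, since it is glued from irreducible pieces along incompressible annuli. Its fundamental group is obtained by amalgamating $G$ with the groups $\pi_1(\wh U_j)$ along the malnormal family $\langle c_j \rangle$. Hence every $\ZZ^2$ subgroup is conjugate into $G$ or into some $\pi_1(\wh U_j)$, and is therefore peripheral. By Thurston's theorem, $\wh W$ is hyperbolizable.

Let $W_n$ be the filling of $\wh W$ along the slopes $t_j c_j^{-n}$. The filled solid tori are primitive, with their frontier annuli in the original cyclic order. Thus there is an orientation-preserving homeomorphism $W \to W_n$ that is the identity on the pages.

Now suppose that $W'$ is marked by $G$, and that $\iota \colon W' \to \wh W$ is a map such that every $q_n \circ \iota$ is a homotopy equivalence. Then $\iota_*$ is injective, and Theorem~\ref{Thm:Filling} gives a convergent sequence in $AH(M)$:
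\begin{equation}\label{Eqn:Sequence}
\rho_n = \chi_n \circ (q_n \circ \iota)_* \: \longrightarrow \: \rho = \chi \circ \iota_* .
\end{equation}
The type of $\rho_n$ is $W_n$, marked by $q_n \circ \iota$. To find the type of $\rho$, we must find a compact core in the cover $\wh W_\iota$ corresponding to $\iota_*(G)$.

\begin{proposition}\label{Prop:Foot}
Fix a diagram and a half-edge $e$ at $v_A$. For a side $X$ of $\tau_A$, let $\calD(X)$ be the diagram obtained by relabeling $e$ with $X$, and relabeling its orbit equivariantly. Let $c$ be pinchable at a side $D$, and let $D'$ be any side. Then there is a convergent sequence $\rho_n \to \rho$ such that $\rho_n$ has diagram $\calD(c^n D')$ for all large $n$, while $\rho$ has diagram $\calD(D)$.
\end{proposition}

\begin{proof}
Let $W$ be the manifold of $\calD(D')$. Let $U$ be a regular neighborhood of the boundary curve $c$ in the piece $M_A$, disjoint from the feet of the handles. This is a primitive solid torus with one frontier annulus $\alpha$. Form $\wh W$ as above, with meridian $t$. The closure $M^-$ of $M_A - U$ is a copy of $M_A$, in which $\alpha$ is a neighborhood of $c$ in the boundary.

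Build the manifold $W'$ of $\calD(D)$ using $M^-$, with the foot of $e$ on $\alpha$. Let $\iota \colon W' \to \wh W$ be the inclusion on all pieces, balls, and handles, except the handle of $e$. Collapse that handle to its core, and map it to the path whose lift does the following:
\begin{itemize}
\item it starts on the lift of $\alpha$ in $D$ preserved by $c$, and crosses the lift of $\wh U$ to reach $t \wt M^-$;
\item it runs inside $t \wt M^-$ to the side $tD'$;
\item it follows the $t$--translate of the old handle $e$.
\end{itemize}
In $W_n$ we have $t = c^n$. Thus the path becomes homotopic to one that runs inside $\wt M_A$ to the side $c^n D'$, and then follows a handle. Consequently $q_n \circ \iota$ induces an isomorphism of dual trees. It is therefore a homotopy equivalence, and the type of $\rho_n$ has diagram $\calD(c^n D')$.

In $\wh W_\iota$, the pieces, balls, and other handles of $W'$ lift to an embedded submanifold. We claim that the interior of the special path misses this submanifold. The only possible intersection occurs in the second stage, if $t \wt M^-$ is an $\iota_*(G)$--translate of $\wt M^-$. In that case $t \in \iota_*(G)$, which is impossible because the centralizer of $c$ in $G$ is $\langle c \rangle$. This proves the claim.

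By general position, the lifted path can be made embedded. Thickening it gives an embedded copy of $W'$ in $\wh W_\iota$, whose inclusion is an isomorphism on $\pi_1$. This is a compact core, so $\rho$ has diagram $\calD(D)$.
\end{proof}

The second limit is the construction of \cite{AC, ACM}, with the handles carried along.

\begin{proposition}\label{Prop:Shuffle}
Let $W$ be the manifold of a diagram in which $\tau_A$ is represented by $M_0$, with all feet disjoint from $V$. Let $W'$ be a shuffle of $W$ along $V$. Then some sequence of representations of type $W$ converges to a representation of type $W'$.
\end{proposition}

\begin{proof}
Drill the cores of the components $U_j$ of $V$. In the cover $S^1 \times \RR \times I$ of $\wh U_j$ corresponding to $\langle c_j \rangle$, each frontier annulus has a bi-infinite sequence of lifts. Choose one lift of each annulus, so that their linear order along $\RR$ induces the cyclic order of $W'$. For large $N$, the solid torus $S^1 \times [-N,N] \times I$ contains the chosen lifts. Attaching the pages to these solid tori gives $W'$, together with an orientation-preserving immersion $\iota \colon W' \to \wh W$.

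The map $q_n \circ \iota$ is the identity on the pages, and restricts to a homotopy equivalence on each solid torus. By the remark after Definition~\ref{Def:Shuffle}, the representation $\rho_n$ of \eqref{Eqn:Sequence} has type $W$.

Now lift $\iota$ to $\wh W_\iota$. Each page maps homeomorphically onto a component of its preimage. Each solid torus maps into a component of the preimage of $\wh U_j$. This component is $S^1 \times \RR \times I$, because $c_j$ generates its own centralizer in $G$. Thus the lift is an embedding, and $\rho$ has type $W'$.
\end{proof}

\begin{corollary}\label{Cor:Relabel}
The component of $AH(M)$ containing the representations with a given diagram depends only on the tree $T$, the components of the spaces $AH(A)$ containing the types $\tau_A$, and the classes of the labels.
\end{corollary}

\begin{proof}
By Theorem~\ref{Thm:Density}, each diagram determines a component. Fix a non-abelian factor $A$ and a component $\calC$. For sides $D, D'$ of a type $\tau$ in $\calC$, write $D \approx_\tau D'$ if replacing the label $D$ by $D'$, on any half-edge of any diagram with $\tau_A = \tau$, never changes the component. This is an $A$--invariant equivalence relation.

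Suppose that $c$ is pinchable at $D$, and that $c^k D' \approx_\tau D'$. Then all the diagrams $\calD(c^{kn} D')$ determine the same component. Components are closed, so Proposition~\ref{Prop:Foot} gives $D \approx_\tau D'$.

The core of a lift of a component of $V_\tau$ is pinchable at every side that meets this lift. Hence all these sides are equivalent, and $\approx_\tau$ descends to a relation on ordinary regions. By Proposition~\ref{Prop:Shuffle}, the component of a diagram then depends on the regions of its labels but not on the choice of $\tau$ in $\calC$. Thus all the relations $\approx_\tau$ agree on regions. The common relation satisfies \eqref{Eqn:P}, so it contains $\sim$.
\end{proof}

\section{Changing the tree}\label{Sec:Trees}

This section removes the dependence on $T$ from Corollary~\ref{Cor:Relabel}. We use the connectedness of the outer space of a free product \cite{GL}, in the following form. Suppose that a finitely generated group acts minimally on two trees with trivial edge stabilizers and the same non-trivial vertex stabilizers. Then the two trees are joined by a finite sequence of such trees, in which consecutive terms differ by collapsing or expanding one orbit of edges.

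\begin{theorem}\label{Thm:Sufficient}
If $\rho$ and $\rho'$ satisfy conditions (1) and (2) of Theorem~\ref{Thm:Main}, then they lie in the same component of $AH(M)$.
\end{theorem}

\begin{proof}
Choose diagrams for $\rho$ and $\rho'$, with trees $T$ and $T'$. By Corollary~\ref{Cor:Relabel}, we may assume that they use the same types $\tau_A$. If $G$ is free, the moves described below connect $T$ to $T'$ directly. So assume that $G$ has a factor.

Enlarge $T$ to a tree $T^+$ as follows. Replace each $v_A$ by a star with center $v_A$ and one leaf $(A,E)$ for each class $E$. Attach each half-edge of $T$ to the leaf given by the class of its label. Deleting the centers and the open edges of the stars leaves a forest, whose components we call \emph{chambers}. The stabilizer of a chamber acts on it minimally and cocompactly, with trivial edge stabilizers. Its non-trivial vertex stabilizers are the groups $H_E$ at the leaves that it contains.

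For $A \neq B$, the leaves $(A,E)$ and $(B,E')$ lie in the same chamber if and only if
\[
\pos_\rho(A,B) = E, \qquad \pos_\rho(B,A) = E', \qquad \pos_\rho(C,A) = \pos_\rho(C,B)
\]
for every factor $C \neq A,B$. Indeed, the last condition says that the path from $v_A$ to $v_B$ passes through no other center. By (2), the chambers of $T^+$ and $(T')^+$ therefore correspond equivariantly. Corresponding chambers contain the same leaves, and have the same stabilizer.

Each chamber of $T^+$ can thus be converted to its partner by collapses and expansions. Perform these moves equivariantly, one orbit of chambers at a time. Contracting the stars at any stage gives a Grushko tree whose half-edges are labeled by classes. By Corollary~\ref{Cor:Relabel}, this determines a component of $AH(M)$.

It remains to check that a collapse does not change this component. A collapsed edge has an endpoint $u$ with trivial stabilizer. If the other endpoint also has trivial stabilizer, the move merges two balls and the type is unchanged. If the other endpoint is a leaf $(A,E)$, choose a side $D$ in the class $E$. Label the edge by $D$ before the collapse, and label all the half-edges coming from $u$ by $D$ afterward. The move then absorbs a ball into $\wt M_A$, and again the type is unchanged.
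\end{proof}

\section{Stable subgroups}\label{Sec:Stable}

We now turn to necessity. Through the end of Section~\ref{Sec:Metric}, fix a non-abelian factor $A \neq G$ and a component $\calC$ of $AH(A)$, with model $M_0$. From now on, each cusp region also counts as a class by itself, with stabilizer $\ZZ^2$.

This section shows that the intersections $H_E \cap H_{E'}$ cannot degenerate anywhere in $\calC$. See Lemmas~\ref{Lem:Intersection} and~\ref{Lem:Product}.

\subsection{Finding the classes}

\begin{lemma}\label{Lem:FG}
There is a compact submanifold $Q \subset M_0$ such that two sides are equivalent if and only if they lie in the same component of its preimage $\wt Q$. In particular, every $H_E$ is finitely generated.
\end{lemma}

\begin{proof}
Call a compact submanifold $Q$ \emph{admissible} if the following hold:
\begin{itemize}
\item $Q$ is a neighborhood of the non-torus components of $\bdy M_0$, and each component of $Q$ contains one of them;
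\item the frontier of $Q$ is a closed, incompressible surface;
\item each component of $Q$ has freely indecomposable fundamental group;
\item sides in the same component of $\wt Q$ are equivalent.
\end{itemize}
A collar is admissible. Suppose that $Q$ is admissible, but does not yet induce the relation $\sim$. We will enlarge it.

First, some pinchable element $c$ has a power preserving two distinct components of $\wt Q$. If two sides meeting the same lift of a component of $V$ lie in distinct components of $\wt Q$, take $c$ to be its core. Otherwise, $Q$ induces an invariant relation on ordinary regions that is strictly finer than $\sim$. This relation must violate \eqref{Eqn:P}, which provides $c$.

Let $K$ be the closure of $M_0 - Q$. In the tree dual to the frontier of $\wt Q$, the power $c^k$ fixes the path between the two components. Hence $K$ contains an essential singular annulus with core $c^k$. This annulus is homotopic into a component of the characteristic submanifold of $K$. Since $c^k$ lies in no $\ZZ^2$, that component is an $I$--bundle or a solid torus. In either case, it contains an embedded essential annulus $R$, a lift of which joins two distinct frontier planes, each preserved by a power of $c$. By \eqref{Eqn:P}, the sides in the two adjacent components of $\wt Q$ are all equivalent.

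Add a neighborhood of $R$ to $Q$. Then add $2$--handles along compressing disks in the complement, for as long as possible, and fill in any complementary balls. Call the result $Q'$. It satisfies the first and last conditions, and induces a strictly coarser partition of the sides.

The fundamental group of a component of $Q'$ is a quotient of a graph of groups. The vertex groups are one-ended, the edge groups are infinite cyclic, and all of them inject into the quotient. In an action on a tree with trivial edge stabilizers, each vertex group fixes a unique point, and adjacent vertex groups fix the same point. Thus the quotient is freely indecomposable. It follows that the frontier of $Q'$ does not compress into $Q'$ either, so $Q'$ is admissible.

The frontiers produced by this process can be made pairwise disjoint. By Haken finiteness, their components fall into finitely many parallelism classes. Two sides lie in the same component of $\wt Q$ exactly when no lift of a frontier component separates them. So only finitely many partitions can occur, and the process stops.
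\end{proof}

\subsection{Intersections and products}

\begin{definition}\label{Def:Stable}
Let $\rho \in AH(M)$. A finitely generated subgroup $L \leq G$ is \emph{$\rho$--stable} if $\rho(L)$ is geometrically finite, and each of its parabolics lies in a rank two abelian subgroup of $\rho(G)$. A subgroup of $A$ is \emph{stable} if it is $\rho$--stable whenever $\rho|_A \in \calC$.

A subset of $A$ is \emph{slim} if it lies in a finite union of products $b_0 L_1 b_1 \cdots L_k b_k$, where $b_i \in A$ and the $L_i$ are stable.
\end{definition}

Finite sets are slim, and so are products of slim sets.

\begin{lemma}\label{Lem:Intersection}
For distinct classes $E, E'$, the subgroup $L = H_E \cap H_{E'}$ is stable.
\end{lemma}

\begin{proof}
This is clear if either class is a cusp region, so assume that neither is. In a geometrically finite structure on $M_0$, both stabilizers are geometrically finite, by Lemma~\ref{Lem:FG} and a theorem of Thurston. Hence $L$ is finitely generated \cite{SS}. By \eqref{Eqn:P}, the group $L$ contains no non-trivial power of a pinchable element.

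Suppose that $\rho|_A \in \calC$. Every rank one cusp of $\HH^3/\rho(A)$ is generated by a simple closed curve on the boundary of a compact core \cite{McCullough}. Such a curve is pinchable. Thus every parabolic of $\rho(L)$ lies in a rank two cusp group.

Suppose that $\rho(L)$ is geometrically infinite. We apply the tameness theorem \cite{Agol, CG} and the covering theorem \cite{Canary:Covering}. They imply that $L$ contains a finite index subgroup of $\pi_1(\Sigma)$, where $\Sigma$ is a subsurface of the boundary of the core facing a degenerate end. Some simple closed curve in $\Sigma$ has its geodesic representative inside a product neighborhood of that end. This curve generates its own centralizer, so it is pinchable, a contradiction.
\end{proof}

\begin{lemma}\label{Lem:Product}
Let $\rho_n \to \rho$ be a convergent sequence of discrete, faithful representations of $G$. Let $L_1, \ldots, L_k$ be $\rho$--stable, and let $b_0, \ldots, b_k \in G$. Suppose that $g_n \in b_0 L_1 b_1 \cdots L_k b_k$, and that $\rho_n(g_n)$ is bounded. Then $g_n$ has a constant subsequence.
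\end{lemma}

\begin{proof}
We use induction on $k$, the case $k = 0$ being trivial. Conjugates of $\rho$--stable subgroups are $\rho$--stable, so we may assume that $g_n = l_{1,n} \cdots l_{k,n}$ with $l_{i,n} \in L_i$. We may also assume that $\rho(L_i)$ has no rank one cusps. To arrange this, adjoin to each such cusp a long independent translation from the ambient rank two group, and apply Maskit's second combination theorem \cite{Maskit}.

Fix $p \in \HH^3$, and set $J_i = L_i \cap L_{i+1}$. Working from left to right, choose $l_{i,n}$ to minimize $d(p, \rho(l)p)$ over its coset $l_{i,n} J_i$, for each $i < k$. If some $l_{i,n}$ has a constant subsequence, we are done by induction. Otherwise, pass to a subsequence so that
\[
\rho(l_{i,n})\, p \to \eta_i \qquad \text{and} \qquad \rho(l_{i,n})^{-1} p \to \xi_i ,
\]
where $\eta_i$ and $\xi_i$ lie in the limit set $\Lambda(\rho(L_i))$.

By Susskind and Swarup \cite{SS}, the group $\rho(J_i)$ is geometrically finite, with limit set $\Lambda(\rho(L_i)) \cap \Lambda(\rho(L_{i+1}))$. It has no rank one cusps. The points $\rho(l_{i,n})^{-1} p$ lie in its Dirichlet domain centered at $p$, and avoid small horoballs at its cusps. Hence $\xi_i \notin \Lambda(\rho(J_i))$, and therefore $\xi_i \neq \eta_{i+1}$.

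By Marden's stability theorem \cite{Marden}, the restriction $\rho_n|_{L_i}$ is conjugate to $\rho|_{L_i}$ by homeomorphisms of the sphere that converge uniformly to the identity. Thus $\rho_n(l_{i,n})$ converges to the constant $\eta_i$, locally uniformly away from $\xi_i$. Composing, we find that $\rho_n(g_n)$ converges to the constant $\eta_1$ away from $\xi_k$. This contradicts boundedness.
\end{proof}

\section{A metric on the classes}\label{Sec:Metric}

Let $\calE$ be the countable set of all classes, including the cusp regions. The goal of this section is Proposition~\ref{Prop:Metric}, which makes two classes close whenever they come near each other outside a large slim set. When the stabilizers $H_E$ form a malnormal family, one could use a metric on the Bowditch boundary \cite{Bowditch}. In general we must first absorb their intersections, an idea also found in the graded relative hyperbolicity of Dahmani and Mj \cite{DM}.

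Let $A$ act on $\HH^3$ by a geometrically finite structure on $M_0$ without rank one cusps. Fix $o \in \HH^3$, and an invariant family of disjoint closed horoballs at the cusp points, missing $o$. The \emph{hull} $\wh E$ of a class $E$ is the convex hull of the limit set of $H_E$. For a cusp region, it is the corresponding horoball.

Each $H_E$ is geometrically finite, so it acts cocompactly on the part of any metric neighborhood of $\wh E$ that lies outside the open horoballs. Thus, for every $r$,
\begin{equation}\label{Eqn:Cosets}
\{ a \in A : d(ao, \wh E) \leq r \} \quad \text{is a finite union of cosets } H_E b .
\end{equation}
There are finitely many orbits of classes. Hence only finitely many hulls come within distance $r$ of $o$.

\begin{proposition}\label{Prop:Metric}
There is a metric $d_\calE$ on $\calE$ with the following property. For all $r, \eta > 0$, there is a slim set $\Sigma$ such that if $a \notin \Sigma$, and both $\wh E$ and $\wh E'$ come within distance $r$ of $ao$, then $d_\calE(E,E') < \eta$.
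\end{proposition}

Fix $\delta > 0$ so that each side of a geodesic quadrilateral in $\HH^3$ lies within $\delta$ of the other three. The \emph{overlap} of distinct classes $E, E'$ is the convex set of points within distance $\delta$ of both hulls. Call a subset $Y \subset \HH^3$ \emph{slim} if $\{a : d(ao, Y) \leq r\}$ is slim for every $r$. A non-empty intersection of cosets $H_E b$ and $H_{E'} b'$ is a coset of $H_E \cap H_{E'}$. So \eqref{Eqn:Cosets} and Lemma~\ref{Lem:Intersection} show that overlaps are slim. Horoballs are slim as well.

\begin{lemma}\label{Lem:Filtration}
There are closed, convex, slim sets $\Omega_0 \subset \Omega_1 \subset \cdots$ such that $\Omega_{m+1}$ contains the $3\delta$--neighborhood of $\Omega_m$, and contains every overlap that meets $\Omega_m$.
\end{lemma}

\begin{proof}
Let $Y$ be a slim set at bounded distance from the convex hull of the limit set of $A$. Let $Y^*$ be the union of $Y$ with all horoballs and overlaps that meet $Y$ at a point outside the open horoballs. Every such point lies within a bounded distance of some $ao$, where $a$ belongs to a fixed slim set. So each added set is the translate, by such an $a$, of one of finitely many slim sets. Hence $Y^*$ is slim. It also remains at bounded distance from the convex hull of the limit set.

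Set $\Omega_0 = \{o\}$. Let $\Omega_{m+1}$ be the closed $3\delta$--neighborhood of the convex hull of $\Omega_m^{**}$. Every point of $\Omega_m^{**}$ is joined to $o$ within this set by at most three geodesic segments. Hence $\Omega_{m+1}$ lies at bounded distance from $\Omega_m^{**}$, and is slim.

Since $\Omega_m$ is connected and contains $o$, the set $\Omega_m^*$ contains every horoball that meets $\Omega_m$. An overlap that meets such a horoball either lies inside it or meets its boundary. Thus $\Omega_m^{**}$ contains every overlap that meets $\Omega_m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Metric}]
Write $E \mathrel{R_m} E'$ if either $E = E'$, or some geodesic segment from $\wh E$ to $\wh E'$ misses $\Omega_m$. These relations are symmetric, and decrease with $m$. They have two further properties.
\begin{enumerate}
\item[(a)] If $E \mathrel{R_{m+1}} E' \mathrel{R_{m+1}} E''$ and $\wh E'$ misses $\Omega_{m+1}$, then $E \mathrel{R_m} E''$.
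\item[(b)] If $\wh E$ and $\wh E'$ both meet $\Omega_m$, and $E \mathrel{R_{m+4}} E'$, then $E = E'$.
\end{enumerate}

For (a), join the two given segments by a segment in $\wh E'$. The fourth side of the resulting quadrilateral misses $\Omega_m$.

For (b), suppose that $E \neq E'$. Choose $x \in \wh E$ and $x' \in \wh E'$ so that $[x,x']$ misses $\Omega_{m+4}$. Choose $y \in \wh E \cap \Omega_m$ and $y' \in \wh E' \cap \Omega_m$. The segment $[y,x]$ contains a point of $\bdy \Omega_{m+1}$ and a point of $\bdy \Omega_{m+3}$. Both points are further than $\delta$ from $[y,y']$ and from $[x,x']$. So both are within $\delta$ of $[y',x'] \subset \wh E'$. The overlap of $E$ and $E'$ thus meets $\Omega_{m+1}$ but is not contained in $\Omega_{m+2}$, contradicting Lemma~\ref{Lem:Filtration}.

Now consider a chain $E_0, \ldots, E_4$ of classes, with consecutive terms related by $R_{m+60}$. By the pigeonhole principle, there is $j \in \{m, m+10, \ldots, m+50\}$ such that each $\wh E_i$ either meets $\Omega_j$ or misses $\Omega_{j+10}$. Use (a) to delete the interior terms of the second kind. Consecutive terms are then related by $R_{j+7}$. By (b), all remaining terms of the first kind are equal. We conclude that $E_0$ and $E_4$ are related by $R_m \circ R_m$. We also conclude that $E_0 = E_4$ if both of their hulls meet $\Omega_m$.

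Set $Z_m = R_m \circ R_m$. We have shown that $Z_{m+60} \circ Z_{m+60} \subset Z_m$. Since the sets $\Omega_m$ exhaust $\HH^3$, we have also shown that $\bigcap_m Z_m$ is the diagonal. Thus the $Z_m$ form a countable base for a Hausdorff uniform structure on $\calE$. Such a structure is induced by a metric $d_\calE$ \cite[Chapter 6]{Kelley}.

Given $r$ and $\eta$, choose $m$ so that $R_m$--related classes are within distance less than $\eta$. Then $\Sigma = \{ a : d(ao, \Omega_m) \leq r \}$ has the required property.
\end{proof}

\section{Continuity of the position}\label{Sec:Continuity}

This section proves that the position is continuous, and then assembles the results stated in the introduction.

\subsection{Counting crossings}

A compact core of a limit need not embed in the approximates. We therefore compare positions by means of intersection numbers, which only require maps.

\begin{theorem}\label{Thm:Continuity}
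Let $A \neq B$ be factors, with $A$ non-abelian, and let $\calC$ be a component of $AH(A)$. Suppose that $\rho_n \to \rho$ in $AH(M)$, where all the restrictions to $A$ lie in $\calC$. Then, for any choices of cores and diagrams,
\[
d_\calE \big( \pos_{\rho_n}(A,B), \, \pos_\rho(A,B) \big) \to 0 .
\]
In particular, taking $\rho_n = \rho$, the position does not depend on these choices.
\end{theorem}

\begin{proof}
It suffices to prove convergence along a subsequence. Choose representatives so that $\rho_n \to \rho$ as homomorphisms. Let $S_n$ and $S$ be the regions behind which $B$ lies, and let $E_n$ and $E$ be their classes. There is nothing to prove if all ordinary regions are equivalent. Otherwise, by Lemma~\ref{Lem:Pinchable}, there is $a \in A$ with $aE \neq E$.

\smallskip
\emph{The maps and the paths.}
The chosen cores give orientation-preserving embeddings $j_n, j \colon \wt K_0 \to \HH^3$, equivariant for $\rho_n|_A$ and $\rho|_A$ respectively. The components of the complement of each image correspond to the regions. Using a partition of unity, construct $\rho_n|_A$--equivariant maps $f_n \colon \wt K_0 \to \HH^3$ that converge to $j$ in $C^1$ on compact sets. For large $n$, these are local diffeomorphisms.

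Choose a non-trivial $b \in B$ such that $\langle b \rangle$ is $\rho$--stable. Any element will do if $B \cong \ZZ^2$; otherwise, take $\rho(b)$ loxodromic. Fix $p \in \HH^3$. Let $\gamma_n$ be the bi-infinite, piecewise geodesic path through the images of $p$ under the sequence
\[
\ldots, \; \rho_n(ab^2), \; \rho_n(ab), \; \rho_n(a), \; 1, \; \rho_n(b), \; \rho_n(b^2), \; \ldots
\]
Define $\gamma$ in the same way from $\rho$. After a small perturbation, $\gamma$ is transverse to $j(\bdy \wt K_0)$ and $\gamma_n$ is transverse to $f_n(\bdy \wt K_0)$. We arrange that $\gamma_n \to \gamma$ segment by segment.

The cosets $A b^k$ are distinct, so $\gamma_n$ leaves every bounded neighborhood of the orbit $\rho_n(A) p$. Its forward end stays at bounded distance from the piece $\wt M_B$. Thus $\gamma_n$ runs from the component of $\HH^3 - j_n(\wt K_0)$ corresponding to $aS_n$ to the one corresponding to $S_n$.

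The preimage $f_n^{-1}(\gamma_n)$ is a compact, oriented $1$--manifold. Record each of its boundary points, with sign, by the adjacent region. This gives an element $\beta_n$ of the free abelian group on regions. The coefficient of a region is the intersection number of $\gamma_n$ with the $f_n$--image of its frontier. The straight-line homotopy from $f_n$ to $j_n$ is equivariant, hence bounded, so it preserves these numbers. With a suitable sign convention, we obtain
\[
\beta_n = [S_n] - [aS_n] .
\]
Likewise, the boundary of $j^{-1}(\gamma)$ gives $[S] - [aS]$.

\smallskip
\emph{Near and far crossings.}
Let $\Delta$ be a compact fundamental domain for the action of $A$ on $\wt K_0$. Call a pair $(k,g)$, with $k \geq 0$ and $g \in A$, a \emph{crossing} if $f_n(g\Delta)$ meets the $k$th forward segment of $\gamma_n$. In that case, $\rho_n(b^{-k} g)$ moves $p$ by a uniformly bounded distance. Since $A \cap B$ is trivial, the element $b^{-k} g$ determines the pair. Since $\rho$ is non-elementary, the injectivity radius of $N_{\rho_n}$ at $p$ is uniformly bounded below. Hence the number of crossings is bounded independently of $n$. The same discussion applies to the remaining segments of $\gamma_n$, using the elements $b^{-k} a^{-1} g$.

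After passing to a subsequence, we may sort the crossings into finitely many sequences $(k_n, g_n)$. Each sequence is either constant, or has no constant subsequence. Call these \emph{near} and \emph{far}, respectively.

For a far sequence, we claim that $g_n$ leaves every slim set. If not, then a subsequence of $b^{-k_n} g_n$ (or of $b^{-k_n} a^{-1} g_n$) lies in a single product of $\rho$--stable subgroups and fixed elements. By Lemma~\ref{Lem:Product}, it has a constant subsequence, and so does $(k_n, g_n)$. This proves the claim. In particular, $g_n$ leaves every finite set.

For large $n$, the $1$--manifold $f_n^{-1}(\gamma_n)$ therefore splits into two disjoint closed parts. The near part lies in a fixed compact set, and maps to a fixed finite collection of segments. By transversality, it is a small perturbation of $j^{-1}(\gamma)$. The far part lies in a bounded number of far translates $g_n \Delta$. Passing from regions to classes, we get
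\begin{equation}\label{Eqn:Balance}
[E_n] - [aE_n] - [E] + [aE] = \sum_{\text{far arcs}} \big( [\text{terminal class}] - [\text{initial class}] \big) .
\end{equation}

\smallskip
\emph{Conclusion.}
Group the far translates into clusters, according to the transitive closure of intersection. There are boundedly many clusters, each containing boundedly many translates. Every far arc lies in one cluster. Only finitely many regions are adjacent to $\Delta$. Thus, if a cluster contains $g_n \Delta$, the hulls of all the classes adjacent to that cluster come within a bounded distance of $g_n o$. By the claim and Proposition~\ref{Prop:Metric}, these classes form a set whose $d_\calE$--diameter tends to $0$.

Let $\mathcal{U}_n$ be the set of classes joined to $E$ by a chain of far arcs. Its diameter tends to $0$, so $aE \notin \mathcal{U}_n$ for large $n$. Now sum the coefficients of \eqref{Eqn:Balance} over $\mathcal{U}_n$. The right-hand side gives $0$. On the left, the term $-[E]$ contributes $-1$, and only $[E_n]$ can cancel it. Hence $E_n \in \mathcal{U}_n$, and $d_\calE(E_n, E) \to 0$.
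\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Sufficiency is Theorem~\ref{Thm:Sufficient}. For necessity, let $X$ be a component of $AH(M)$. Restriction to a factor is continuous, so (1) holds on $X$. Condition (2) is automatic if $A \cong \ZZ^2$. Otherwise, Theorem~\ref{Thm:Continuity} says that $\rho \mapsto \pos_\rho(A,B)$ is a continuous map from $X$ to the countable metric space $\calE$. A countable metric space is totally disconnected, so this map is constant.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{Cor:Dichotomy}]
If each $\calC_i$ has one class of sides, then condition (2) is vacuous on $X$. Hence $X$ is connected.

Otherwise, let $A = A_i$ have more than one class. Take any diagram for a point of $X$. Since $G \neq A$, there is a half-edge $e$ at $v_A$; let $D$ be its label. Since the tree is minimal, some factor $B$ lies in the direction of $e$. Choose $c$ pinchable at $D$, and a side $D'$ that is not equivalent to $D$. Proposition~\ref{Prop:Foot} gives a sequence $\rho_n \in X$ converging to a point with the given diagram, such that $\pos_{\rho_n}(A,B)$ is the class of $c^n D'$. These classes are pairwise distinct by Lemma~\ref{Lem:Pinchable}. By Theorem~\ref{Thm:Main}, the $\rho_n$ lie in pairwise distinct components.
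\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Surface}]
For a closed, orientable surface $S$, the only type is $S \times I$, so $AH(\pi_1(S))$ is connected. A non-separating curve is pinchable at both sides and preserves both. By \eqref{Eqn:P}, there is one class. Thus $AH(M)$ is connected by Theorem~\ref{Thm:Main}.

Now let $G = \pi_1(S) * \langle x, y \rangle$. Attach two handles to $S \times I$: the first joins the two boundary components, and the second has both feet on one component. Mark the result so that the handles represent $x$ and $x^{-n} y$, respectively. Algebraic intersection with $S$ defines a homomorphism $G \to \ZZ$, which is an invariant of the type. With a suitable orientation, it sends $x$ to $1$ and $y$ to $n$. Hence there are infinitely many types.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Acyl}]
Every type for a factor is acylindrical \cite{Johannson}. Thus $V$ is empty, and distinct sides have trivially intersecting stabilizers. Equality therefore satisfies \eqref{Eqn:P}, and every class is a single side. The proof of Theorem~\ref{Thm:Sufficient} then involves no shuffling and no relabeling, so it never changes the type. Thus two points in the same component have the same type, and the converse is Theorem~\ref{Thm:Density}. Each factor has infinitely many sides, so the proof of Corollary~\ref{Cor:Dichotomy} gives infinitely many types accumulating on any given one.
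\end{proof}

\end{document}
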